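# Two-phase Navier–Stokes flow in two dimensions with arbitrary viscosity contrast: well-posedness and finite-time corner formation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gancedo, García-Juárez and Luna-Velasco proved that a $C^{1+\gamma}$ interface between two viscous fluids on $\mathbb T^2$ stays regular for all time, vacuum allowed, if the viscosity contrast is small. We extend their theorem to arbitrary contrast. The solution exists and is unique locally in time, and it is global if the product of the contrast and the energy norm is small. We then show that some such condition is necessary. For any two distinct viscosities and every sufficiently small $\gamma$, there is a $C^{1+\gamma}$ interface which, with smooth initial velocity and no forcing, forms a corner in finite time.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\mathbb Z)^2$ consider
$$\dot\rho=\dot\mu=0,\qquad \rho\dot u=\operatorname{div}(\mu\mathbb Du-PI),\qquad \operatorname{div}u=0. \tag{1.1}$$
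A dot denotes $D_t=\partial_t+u\cdot\nabla$, $(\nabla u)_{ij}=\partial_ju_i$, and $\mathbb Du=\nabla u+\nabla u^T$. Let $X$ be the flow of $u$. The two *phases* are $D(t)=X(t,D_0)$ and $\mathbb T^2\setminus\overline{D(t)}$. Lions [L] asked whether the regularity of a patch persists.

### Previous results

For constant viscosity the answer is yes, even with vacuum [DM]. That theory now reaches critical velocities [SV, V].

For small viscosity contrast, Desjardins [D] obtained $H^1$ bounds, and interface regularity was propagated for positive density in [PZ, GG]. The strongest such result is [GGL, Theorem 1.4]. It allows vacuum, a $C^{1+\gamma}$ interface, piecewise $C^\gamma$ coefficients and $u_0\in H^s$ with $s>\gamma$. The recent regularity and decay results [FLW, PW] also assume small contrast.

For large contrast, Liao and Zimmermann [LZ] proved global well-posedness on $\mathbb R^2$ for $W^{2,2+\epsilon}$ interfaces and $u_0\in H^1\cap\dot H^{-1}$, under a smallness condition. They record global well-posedness without smallness as open. One-phase free surfaces can self-intersect [CCFGG, CS], but we know of no earlier example in which a $C^{1+\gamma}$ interface loses its regularity under (1.1) with smooth initial velocity.

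### New results

Write $\|\cdot\|_p$ for the $L^p$ norm and $|g|_\rho=\|\sqrt\rho\,g\|_2$, with inner product $(\cdot,\cdot)_\rho$. Let $[g]_\gamma$ be the Hölder seminorm over pairs of points in the same phase, and $\|g\|_{\mathcal C^\gamma}=\|g\|_\infty+[g]_\gamma$.

A *solution* on $[0,T]$ is a divergence-free $u\in L^2H^1\cap L^1W^{1,\infty}$, with $\rho,\mu$ transported by $X$, such that $\sqrt{\rho_0}\,u\circ X\in W^{1,1}(0,T;L^2)$ has initial value $\sqrt{\rho_0}u_0$ and the momentum equation holds for a.e. $t$. This class contains the solutions of [GGL].

**Theorem 1.** *Let $0<\gamma<s\le1$ and let $D_0$ be an open set with $C^{1+\gamma}$ boundary. Let $\mu_0\in\mathcal C^\gamma$ with $0<\mu_*\le\mu_0\le\mu^*$, let $0\le\rho_0\in L^\infty$ with $\rho_0\not\equiv0$, and let $u_0\in H^s$ be divergence free. Then (1.1) has a unique solution on a maximal interval $[0,T^*)$. It satisfies $\|\nabla u\|_{\mathcal C^\gamma}\in L^1_{\rm loc}[0,T^*)$ and $\partial D\in C([0,T^*);C^{1+\gamma})$. Moreover:*

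*(i) If $T^*<\infty$, then $\int_0^{T^*}\|\nabla u\|_\infty\,dt=\infty$.*

*(ii) $T^*=\infty$ if $(\sup\mu_0-\inf\mu_0)\,\|\sqrt{\rho_0}u_0\|_2\le\delta$. Here $\delta>0$ depends only on $\gamma,s,\mu_*,\mu^*,\|\rho_0\|_\infty,\int\rho_0$, the $C^{1+\gamma}$ character of $D_0$, and bounds for $[\mu_0]_\gamma$ and $\|u_0\|_{H^s}$.*

This contains [GGL, Theorem 1.4], whose time-weighted estimates are recovered at the end of Section 3. Our main result shows that a smallness condition cannot be avoided.

**Theorem 2.** *Let $0<\mu^+<\mu^-$, let $\rho^\pm\ge0$ be not both zero, and put*
$$k=\frac4\pi\,\frac{\mu^--\mu^+}{\mu^-+\mu^+}.$$
*For every sufficiently small $\gamma>0$ there are a smooth divergence-free $u_0$ and an even periodic $h_0\in C^{1+\gamma}$, smooth away from $0$, with the following property. Let*
$$D_0=\{h_0(x_1)<x_2<1-h_0(x_1)\},$$
*and let $(\rho_0,\mu_0)$ equal $(\rho^+,\mu^+)$ in $D_0$ and $(\rho^-,\mu^-)$ outside. Then $T^*\le1$.*

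*The lower boundary of $D(t)$ is a graph. As $t\uparrow T^*$ it converges uniformly to an even Lipschitz function $h_*$ with a corner:*
$$\frac{\gamma}{2k}\le h_*'\le\frac{2\gamma}{k}\quad\text{a.e. on some interval }(0,x_0).$$
*As $\gamma\to0$, we have $\|h_0\|_{C^{1+\gamma}}\to0$ and $u_0\to0$ in $C^\infty$.*

If $\rho^+\ne\rho^-$, then $\mu$ is an affine function of $\rho$, so these data satisfy every hypothesis of [GGL, Theorem 1.4] except the smallness of the contrast. That hypothesis therefore cannot be dropped, and its threshold cannot be an absolute constant. Together, the two theorems show that for two homogeneous fluids, *all $C^{1+\gamma}$ interfaces, $0<\gamma<1$, stay regular for all smooth initial velocities if and only if the viscosities are equal.* We do not decide whether a smooth interface can become singular.

The mechanism is a feedback. Tangential compression steepens the interface, and a slope $p$ amplifies the compression at scale $x$ by about $\exp(k\int_x^1p\,dy/y)$. The corresponding lobe-and-cusp shapes are known in structural geology and were studied by formal expansion in [F]. Using a small Hölder exponent to reduce a nonlocal equation to a solvable model is an idea of Elgindi [E].

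## 2. The Stokes transmission problem

Suppose that in each disc of radius $r\le1/4$ centred on $\partial D$, the set $D$ is the region above a graph $h$, in suitable orthonormal coordinates centred there. We call $(D,\mu)$:

- *$(r,\omega)$-flat* if $|h'|\le\omega$, and $|\mu(x)-\mu(y)|\le\omega$ for $x,y$ in the same phase with $|x-y|\le r$;
- *$r$-regular* if $h'(0)=0$ and $[h']_\gamma,[\mu]_\gamma\le r^{-\gamma}$.

An $r$-regular pair is $(\lambda r,\lambda^\gamma)$-flat for $\lambda\le1$. Put $p_\gamma=2/(1-\gamma)$. The next lemma is of standard type; compare [DK, CDX].

**Lemma 3.** *Let $\mu_*\le\mu\le\mu^*$, and let $(w,q)\in H^1\times L^2$, with $\int q=0$, solve*
$$-\operatorname{div}(\mu\mathbb Dw)+\nabla q=f+\operatorname{div}G,\qquad\operatorname{div}w=g. \tag{2.1}$$

*(a) For $2\le p<\infty$ there is $\omega_0(p,\mu_*,\mu^*)>0$ such that, if $(D,\mu)$ is $(r,\omega_0)$-flat,*
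$$\|(\nabla w,q)\|_p\le C_r(\|f\|_2+\|(G,g)\|_p). \tag{2.2}$$
*If $\sup\mu-\inf\mu\le\omega_0$, this holds with no condition on $D$.*

*(b) If $(D,\mu)$ is $r$-regular, then $\|(\nabla w,q)\|_{\mathcal C^\gamma}\le C_r(\|f\|_{p_\gamma}+\|(G,g)\|_{\mathcal C^\gamma})$. If also $G=0$ and $g=0$, then, with $C$ independent of $r$,*
$$[\nabla w]_\gamma\le C(\|f\|_{p_\gamma}+r^{-\gamma}\|\nabla w\|_\infty). \tag{2.3}$$

*Proof.* First work on $\mathbb R^2$, with $f=0$ and $\mu=\mu^\pm$ constant on $\{\pm x_2>0\}$. Let $\mathcal Y$ be $L^p\cap L^2$ or $\mathcal C^\gamma\cap L^2$.

Let $(w^0,q^0)$ solve the problem with viscosity $1$ and data $(G,\mu g)$. Then $(\nabla w^0,q^0)$ is obtained from the data by even Calderón–Zygmund operators. These preserve $\mathcal Y$; in the Hölder case this is because their kernels have mean zero on half-circles (cf. [MOV]).

Let $z^\pm$ be the Stokes flows in the two half-planes with boundary value $U=2w^0/(\mu^++\mu^-)$. By Fourier transform, their stresses applied to $e_2$ equal $\mp2|\partial_1|U$ on the boundary. Hence
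$$\mu^\pm w=w^0\pm\tfrac12(\mu^+-\mu^-)z^\pm$$
satisfies both transmission conditions. The half-plane Dirichlet estimates [ADN, Ga] give $\|(\nabla w,q)\|_{\mathcal Y}\le C\|(G,g)\|_{\mathcal Y}$.

In general, rescale a small disc to unit size, cut off $w$ and $q$, and flatten the interface by $(x_1,x_2)\mapsto(x_1,x_2-h(x_1))$. This gives the model problem with coefficients perturbed slightly in $L^\infty$ in case (a). At radius $\lambda r$ with $\lambda$ small, the perturbation is small in $\mathcal C^\gamma$ in case (b). A Neumann series inverts the perturbed problem both in $\mathcal Y$ and in $L^2$. Discs away from the interface are treated in the same way, without flattening.

The cutoff produces $G,g$ terms involving $w$, and $f$ terms involving $\nabla w,q,G$. A compactly supported mean-zero $f\in L^m$ is the divergence of a compactly supported $W^{1,m}$ field. Taking $m=2$, and using the global $L^2$ estimate, gives (a). Taking $m=p_\gamma$ then gives (b).

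For (2.3), subtract the means of $w$ and $q$ on the rescaled disc before cutting off, and bound the local $L^2$ norm of $q$ by those of $\nabla w$ and $f$. Pairs of points at distance $\gtrsim r$ are controlled by $\|\nabla w\|_\infty$. The last assertion of (a) is a direct perturbation of constant viscosity. ∎

We also use three standard inequalities. The first is Wente's inequality [CLMS]:
$$\|\nabla\Delta^{-1}\det(\nabla f,\nabla g)\|_2\le C\|\nabla f\|_2\|\nabla g\|_2.$$
The second is Poincaré's inequality $\|g\|_{H^1}\le C(\|\nabla g\|_2+|\int\rho g|)$. The third follows from it by Hölder's and Sobolev's inequalities:
$$\|\rho g\|_p\le C|g|_\rho^{1-\alpha}\|\nabla g\|_2^\alpha\qquad\text{if }\textstyle\int\rho g=0,\quad 0\le1-\frac2p<\alpha\le1. \tag{2.4}$$
By a Galilean transformation we assume $\int\rho_0u_0=0$.

## 3. Local existence and uniqueness

We use Lagrangian coordinates, so $\rho=\rho_0$ in this section. The treatment of the divergence constraint is modelled on [DM].

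Put $\nu=(s-\gamma)/3$. For $T\le1$ define
$$\mathcal N(v)^2=\int_0^T\Big(\sum_{j\le2}\|t^j\partial_t^j\nabla v\|_2^2+t^{1-\nu}\sum_{j\le1}\|t^j\partial_t^j\nabla v\|_{\mathcal C^\gamma}^2\Big)dt.$$
Let $\mathcal N(\bar v)\le\varepsilon_0$, with $\varepsilon_0$ small. Set $Y=\int_0^t\bar v$ and $A=\operatorname{adj}(I+\nabla Y)$. Cauchy–Schwarz and Sobolev's inequality on $[t/2,t]$ give
$$\|A-I\|_{\mathcal C^\gamma}+t\|\nabla\bar v\|_{\mathcal C^\gamma}+t^{1/2}\|\nabla\bar v\|_2+t^{3/2}\|\nabla\bar v_t\|_2\le C\varepsilon_0. \tag{3.1}$$
Put $\mathbb D_Av=\nabla vA+(\nabla vA)^T$ and $a(v,\varphi)=\frac12\int\mu_0\mathbb D_Av:\mathbb D_A\varphi$. By Korn's inequality, $a$ is coercive on $\dot H^1$. We solve the linear problem
$$(v_t,\varphi)_\rho+a(v,\varphi)=\int q\operatorname{tr}(\nabla\varphi A)\quad(\varphi\in H^1),\qquad\operatorname{tr}(\nabla vA)=0, \tag{3.2}$$
with initial value $u_0$.

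**The constraint.** Define
$$Q[Y]\xi=\nabla\Delta^{-1}\operatorname{tr}(\nabla\xi\operatorname{adj}\nabla Y)=\nabla\Delta^{-1}\operatorname{div}((\operatorname{adj}\nabla Y)\xi).$$
This operator is linear in $Y$. Its norms on $L^2$ and on $\dot H^1$ are at most $C\|\nabla Y\|_\infty$. By Wente's inequality,
$$\|Q[Y]\xi\|_2\le C\|\nabla Y\|_2\|\nabla\xi\|_2. \tag{3.3}$$
Thus $\Pi=(I+Q[Y])^{-1}$ maps the divergence-free fields onto $\{v:\operatorname{tr}(\nabla vA)=0\}$, and $\Pi_t=-\Pi Q[\bar v]\Pi$.

**Galerkin estimates.** Replace $\rho_0$ by $\rho_0+1/n$. Let $\xi$ and $\varphi$ range over divergence-free trigonometric polynomials of degree at most $n$. With $v=\Pi\xi$, solve the linear ODE
$$(v_t,\Pi\varphi)_\rho+a(v,\Pi\varphi)=0, \tag{3.4}$$
starting from the Fourier truncation of $u_0$.

Testing with $\xi$ gives the energy identity. Next let $\psi$ be the truncation of $\xi(0)$ at frequency $\tau^{-1/2}$, and test with $\xi-\psi$. For $z=v-\Pi\psi$ this gives
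$$\tfrac12\tfrac d{dt}|z|_\rho^2+a(z,z)=-(\Pi_t\psi,z)_\rho-a(\Pi\psi,z).$$
By (3.3), $\int_0^\tau\|\Pi_t\psi\|_2\le C\tau^{1/2}\|\nabla\psi\|_2$. Hence, up to an error vanishing as $n\to\infty$,
$$\int_0^\tau\|\nabla v\|_2^2\le CK(\tau),\qquad K(\tau)=\min\Big\{|u_0|_\rho^2,\ \sum_l\min(1,\tau|l|^2)|\hat u_0(l)|^2\Big\}. \tag{3.5}$$
This constant depends only on $\mu_*,\mu^*,\|\rho_0\|_\infty$. The same estimate gives $|v(t)-\xi(0)|_\rho\le Ct^{s/2}\|u_0\|_{H^s}$.

For time derivatives, set $t=\tau t'$ and multiply $(\cdot,\cdot)_\rho$ by $\tau^{-1}$, which preserves (3.4). Primes now denote $d/dt'$. Let $\tilde a=a(\Pi\cdot,\Pi\cdot)$. By (3.1) and (3.3), the following hold on $[1/4,1]$, for some $b$ with $\|b\|_{L^2}\le C$:

- from $\dot H^1$ to the rescaled weighted $L^2$, the norms of $\Pi',\Pi'',\Pi'''$ are at most $C,C,b$;
- on $\dot H^1$, the norms of $\Pi',\tilde a,\tilde a'$ are at most $C$, and those of $\Pi'',\tilde a''$ are at most $b$.

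Put $e_j=|\Pi\xi^{(j)}|_\rho$ and $n_j=\sum_{i\le j}\|\nabla\xi^{(i)}\|_2$. For $j=1,2$, differentiate (3.4) $j-1$ times, respectively $j$ times, and take $\varphi=\xi^{(j)}$. This gives
$$e_j^2\le Cn_{j-1}n_j,\qquad (e_j^2)'+cn_j^2\le C\big(e_j^2+n_{j-1}^2+(j-1)b^2n_0^2\big).$$
Multiply the second inequality by $\omega^2$, where $\omega$ is a cutoff vanishing at the left endpoint. By the first, $C\omega e_j^2\le\frac c2\omega^2n_j^2+Cn_{j-1}^2$. The case $j=1$ then bounds $\int n_1^2$, and so $\sup n_0^2$, on $[1/3,1]$ by $C\int_{1/4}^1n_0^2$. The case $j=2$ does the same for $\int n_2^2$ on $[1/2,1]$.

Scaling back and taking weak limits, we obtain $v$ with $\int\rho_0v=0$ and
$$\int_{\tau/2}^\tau\Big(t|v_t|_\rho^2+t^3|v_{tt}|_\rho^2+\sum_{j\le2}\|t^j\partial_t^j\nabla v\|_2^2\Big)dt\le CK(\tau)\qquad(\tau\le T). \tag{3.6}$$
The map $\varphi\mapsto\operatorname{tr}(\nabla\varphi A)$ takes $H^1$ onto the mean-zero $L^2$ functions. So there is a mean-zero pressure $q$ satisfying (3.2).

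**Hölder estimates.** At each time, (3.2) is (2.1) with $f=-\rho_0v_t$ and with $G,g$ linear in $(\nabla v,q)$. The coefficients of $G,g$ are polynomials in $A$ that vanish at $A=I$. By Lemma 3(b) and a Neumann series, the solution operator $L^{p_\gamma}\to\mathcal C^\gamma$ is bounded and depends smoothly on $\nabla Y\in\mathcal C^\gamma$. With (3.1),
$$\|(\nabla v,q)\|_{\mathcal C^\gamma}+t\|\partial_t(\nabla v,q)\|_{\mathcal C^\gamma}\le C(\|\rho_0v_t\|_{p_\gamma}+t\|\rho_0v_{tt}\|_{p_\gamma}).$$
Apply (2.4) with $\alpha=\gamma+\nu$, and sum (3.6) over $\tau=2^{-i}T$. Since $K(\tau)\le C\min(|u_0|_\rho^2,\tau^s\|u_0\|_{H^s}^2)$,
$$\mathcal N(v)\le C\Big(\sum_\tau\tau^{\nu-s}K(\tau)\Big)^{1/2}\le C\mathcal M,\qquad\mathcal M:=(T|u_0|_\rho)^{\nu/3}\|u_0\|_{H^s}^{1-\nu/3}. \tag{3.7}$$
The same bound holds for $\|t^{1/2}q\|_{L^2L^\infty}$ and for $\int_0^T(|v_t|_\rho+\|\rho_0v_t\|_{p_\gamma}+t^{1/2}\|\nabla v_t\|_2)\,dt$. If $\mathcal M$ is small, then $\mathcal N(v)\le\varepsilon_0$.

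**Contraction.** Let $v^1,v^2$ correspond to $\bar v^1,\bar v^2$, and put $d=\|\nabla(\bar v^1-\bar v^2)\|_{L^2L^2}$. Then $\|A^1-A^2\|_2\le t^{1/2}d$. Set $w=\Pi^1Q[Y^1-Y^2]v^2$. Using (3.3),
$$\|\nabla w\|_2\le Cdt^{1/2}\|\nabla v^2\|_\infty,$$
$$\|w_t\|_2\le C\big(\|\nabla\bar v^1\|_2\|\nabla w\|_2+\|\nabla(\bar v^1-\bar v^2)\|_2\|\nabla v^2\|_2+dt^{1/2}\|\nabla v^2_t\|_2\big).$$
So $\|\nabla w\|_{L^2L^2}+\|w_t\|_{L^1L^2}\le C\mathcal Md$. The field $z=v^1-v^2+w$ satisfies $\operatorname{tr}(\nabla zA^1)=0$ and $|z(0)|_\rho=0$. Subtracting the two equations gives
$$\tfrac12\tfrac d{dt}|z|_\rho^2+a^1(z,z)=(w_t,z)_\rho+a^1(w,z)+(a^2-a^1)(v^2,z)-\int q^2\operatorname{tr}(\nabla z(A^2-A^1)).$$
The last two terms are at most $Cdt^{1/2}\|(\nabla v^2,q^2)\|_\infty\|\nabla z\|_2$. Therefore
$$\|\nabla(v^1-v^2)\|_{L^2L^2}\le C\mathcal Md. \tag{3.8}$$

For small $\mathcal M$ the Picard iterates converge in $L^2H^1$. The limit inherits all the bounds and solves (3.2) with $\bar v=v$. Then $X=\mathrm{id}+Y$ is bi-Lipschitz, and $\partial_t\det\nabla X=\operatorname{tr}(\nabla vA)=0$. So $u=v\circ X^{-1}$ solves (1.1).

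About the first solution, (3.8) uses only the regularity in our definition of solution, the smallness of $\|\nabla Y^1\|_\infty$, and a bound on $\|\nabla\bar v^1\|_{L^2L^2}$. It therefore proves local uniqueness.

Since $u(t)\in H^1$ for $t>0$, we can restart. This gives the unique maximal solution. It continues as long as $\|u\|_{H^1}$ stays bounded and $(D(t),\mu(t))$ stays $r$-regular for a fixed $r$. On $(0,T^*)$ it satisfies
$$u\circ X\in H^2_{\rm loc}H^1,\qquad(\nabla u,P)\circ X\in H^1_{\rm loc}L^\infty. \tag{3.9}$$

For $s<1$ we have $\sum_\tau\tau^{-s}K(\tau)\le C\|u_0\|_{H^s}^2$. So (3.6) also gives the weighted estimates of [GGL]:
$$t^{\frac{1-s}2}\sqrt\rho\dot u,\ t^{1-\frac s2}\nabla\dot u\in L^2L^2,\qquad t^{\frac{1-s}2}\nabla u,\ t^{1-\frac s2}\sqrt\rho\dot u\in L^\infty L^2.$$

## 4. Estimates that need only flatness

The next proposition uses energy estimates for material derivatives, as in [H, D, GGL]. Its constants involve no Hölder norm, so it remains valid while a shallow corner forms.

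**Proposition 4.** *Let $u_0\in H^1$, $\|\nabla u_0\|_2\le M$ and $T<T^*$. Suppose that (2.2) holds for $p=4,8$ with a fixed constant at all times in $[0,T]$. With $\underline t=\min(t,1)$,*
$$\|\nabla u\|_2+\underline t^{1/2}|\dot u|_\rho+\underline t\,\|\nabla\dot u\|_2\le Ce^{-ct}\|\nabla u_0\|_2\qquad(0<t\le T). \tag{4.1}$$
*Here $c,C$ depend only on that constant and on $M,\mu_*,\mu^*,\|\rho_0\|_\infty,\int\rho_0$.*

*Proof.* The computations are justified by (3.9). Write $w=\dot u$, $L=\nabla u$, $\sigma=\mu\mathbb Du-PI$ and $\mathcal E(\varphi)=\frac14\int\mu|\mathbb D\varphi|^2$. Since $L$ is trace free, $L^2=\frac12gI$ with $g=-2\det L$. The energy identity and Poincaré's inequality give
$$\int_t^T\mathcal E(u)\le Ce^{-2ct}\|\nabla u_0\|_2^2.$$

Testing with $w$ gives $\frac d{dt}\mathcal E(u)+|w|_\rho^2=\int Pg$. Let $-\Delta V+\nabla P_0=-\rho w$ with $\operatorname{div}V=0$. Then $\|\nabla V\|_2\le C\|L\|_2$ and $\|(\nabla^2V,\nabla P_0)\|_2\le C|w|_\rho$. By (2.2) with $G=-\nabla V$,
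$$\|(L,P-P_0)\|_4^2\le C\|L\|_2|w|_\rho.$$
Using Wente's inequality for $\int P_0g$, we get $|\int Pg|\le C|w|_\rho\|L\|_2^2$. Hence $\frac d{dt}\mathcal E(u)+\frac12|w|_\rho^2\le C\mathcal E(u)^2$.

By (3.5), $\liminf_{t\to0}\mathcal E(u)\le C\|\nabla u_0\|_2^2$. Apply Gronwall's lemma, starting for $t\ge1$ from a time in $[t-1,t]$ where $\mathcal E(u)$ is at most its average. This yields
$$\mathcal E(u(t))+\int_t^T|w|_\rho^2\le Ce^{-2ct}\|\nabla u_0\|_2^2. \tag{4.2}$$

Applying $D_t$ to the equation gives
$$\rho\dot w=\operatorname{div}\Xi,\qquad\Xi=\dot\sigma+G=\mu\mathbb Dw-qI+G,\qquad\operatorname{div}w=g,$$
where $G=-\sigma L^T$ and $q=\dot P+\mu g$. Abbreviate $W_0=|w|_\rho$ and $W_1=|\dot w|_\rho$. By (2.2),
$$\|(L,\sigma)\|_8\le CW_0,\qquad\|(\nabla w,q,\Xi,\dot\sigma,\dot L)\|_4\le C(W_1+W_0^2).$$
Choose $C_1$ so large that $\mathcal F=\mathcal E(w)+\int G:\nabla w+C_1\|G\|_2^2$ is comparable to $\|(\nabla w,G)\|_2^2$.

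Testing with $w$ gives $\frac12(W_0^2)'+2\mathcal E(w)=\int(qg-G:\nabla w)$. Since $\|g\|_{4/3}\le C\|L\|_4\|L\|_2\le CW_0$,
$$(W_0^2)'+c_1\mathcal F\le C(W_0W_1+W_0^2+W_0^4).$$
Testing with $\dot w$ gives
$$W_1^2+\frac d{dt}\Big(\mathcal E(w)+\int G:\nabla w\Big)=\int\big(\dot G:\nabla w+q\dot g-\Xi:(\nabla w\,L)\big).$$
Here $\dot g=2\operatorname{tr}(L\nabla w)$ and $\|\dot G\|_2\le CW_0(W_1+W_0^2)$. It follows that
$$\mathcal F'+\tfrac12W_1^2\le CW_0^2\mathcal F+CW_0^4.$$
Thus $Z=(t-t_0)W_0^2+\frac{c_1}2(t-t_0)^2\mathcal F$ satisfies $Z'\le CW_0^2(1+Z)$ for $0\le t-t_0\le1$. By (4.2), $Z(t)\le C\int_{t_0}^tW_0^2$. Taking $t_0=t-\underline t/2$ proves (4.1). ∎

**Proof of Theorem 1(i).** Suppose $T^*<\infty$ and $\int_0^{T^*}\|\nabla u\|_\infty<\infty$. Then $X$ is uniformly bi-Lipschitz, and $\nabla X$ converges uniformly on each closed phase as $t\uparrow T^*$. So $(D(t),\mu(t))$ is $(r,\omega_0)$-flat for a fixed $r$. Proposition 4, applied from a positive time, bounds $\|u\|_{H^1}$ and $\|\rho\dot u\|_{p_\gamma}$ near $T^*$.

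The pair is also $r(t)$-regular with $r(t)^{-\gamma}\le C(1+[\nabla X]_\gamma)$. By (2.3),
$$\frac d{dt}[\nabla X]_\gamma\le C\|\rho\dot u\|_{p_\gamma}+C(1+[\nabla X]_\gamma)\|\nabla u\|_\infty.$$
Hence $r(t)$ is bounded below and the solution continues, a contradiction. ∎

**Proof of Theorem 1(ii).** One of the two factors is at most $\sqrt\delta$.

*Small energy.* By (3.6) and (3.7), the solution exists on $[0,1]$, and both $\int_0^1\|\nabla u\|_{\mathcal C^\gamma}$ and $\|\nabla u(1)\|_2$ tend to $0$ with $\delta$. As long as $\int_0^t\|\nabla u\|_{\mathcal C^\gamma}\le1$, the pair $(D,\mu)$ is uniformly regular. Then Lemma 3(b), (2.4) and (4.1) give $\int_1^t\|\nabla u\|_{\mathcal C^\gamma}\le C\|\nabla u(1)\|_2$. For small $\delta$ the integral therefore never reaches $1$, and (i) applies.

*Small contrast.* Now (2.2) holds regardless of the geometry. By (3.7), (4.1) and (2.4), $\int_0^{T^*}\|\rho\dot u\|_{p_\gamma}\le C$, independently of $\delta$. Let $\mu_c=\inf\mu_0$, and let $V$ be the Stokes flow with viscosity $\mu_c$ and force $-\rho\dot u$. Then $\int_0^{T^*}\|\nabla V\|_{C^\gamma}\le C$, and $u-V$ solves (2.1) with $G=(\mu-\mu_c)\mathbb DV$, $f=0$ and $g=0$.

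By interpolation, $\|\mu_0-\mu_c\|_{\mathcal C^{\gamma/2}}\le C\delta^{1/4}$. As long as $\int_0^t\|\nabla(u-V)\|_{\mathcal C^{\gamma/2}}\le1$, the pair is uniformly regular for the exponent $\gamma/2$. Lemma 3(b) then bounds this integral by $C\delta^{1/4}$. So it never reaches $1$, and (i) applies again. ∎

## 5. The velocity on a symmetric interface

From now on we are in the setting of Theorem 2, with data invariant under the reflections $x_1\mapsto-x_1$ and $x_2\mapsto1-x_2$. By uniqueness the solution has the same symmetries. In particular $\int u=\int\rho u=0$.

Fix a time at which the lower interface $\Gamma$ is the graph of a mean-zero function $h$ with $|h'|\le1/8$. Write
$$p=h',\qquad U(x)=u(x,h(x)),\qquad S=-U_1',\qquad W=U_2'-pU_1'.$$
Thus $S$ is the horizontal compression rate, and $W$ is the rate of change of the slope along particles. Put $J=[-\frac32,\frac32]$ and
$$m(x,y)=\frac{h(x)-h(y)}{x-y},\qquad\Phi(m)=\int_0^m\frac{(1,\lambda)\otimes(1,\lambda)}{(1+\lambda^2)^2}\,d\lambda.$$
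The following is a localized form of the classical boundary integral equation [RA].

**Lemma 5.** *There is a divergence-free field $V$ on $\Omega=[-\frac54,\frac54]\times[-\frac14,\frac14]$, symmetric under $x_1\mapsto-x_1$, such that*
$$U(x)=V(x,h(x))+\frac k2\int_J\Phi(m(x,y))\,U'(y)\,dy\qquad(|x|\le\tfrac54), \tag{5.1}$$
$$F:=\|\nabla V\|_{C^{1/2}(\Omega)}\le C(\|\rho\dot u\|_4+\|u\|_\infty). \tag{5.2}$$
*The constant depends only on $\mu^\pm$.*

*Proof.* Let $n$ be the upward normal and $[\mu]=\mu^+-\mu^-$. In $\Omega'=(-\frac32,\frac32)\times(-\frac12,\frac12)$,
$$\mathbb D(\mu u)=\mu\mathbb Du+[\mu](U\otimes n+n\otimes U)\delta_\Gamma,\qquad\operatorname{div}(\mu u)=[\mu](U\cdot n)\delta_\Gamma.$$
Consider the Stokes double layer over the part $\Gamma_J$ of $\Gamma$ above $J$:
$$\mathcal D(\mathbf x)=\frac1\pi\int_{\Gamma_J}\frac{(\mathbf r\cdot n)(\mathbf r\cdot U)\,\mathbf r}{|\mathbf r|^4}\,ds(\mathbf y),\qquad\mathbf r=\mathbf x-\mathbf y.$$
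In $\Omega'$ its divergence is $(U\cdot n)\delta_\Gamma$, and $\operatorname{div}(\mathbb D\mathcal D-(U\otimes n+n\otimes U)\delta_\Gamma)$ is a gradient. So $v=\mu u-[\mu]\mathcal D$ solves the Stokes system with viscosity $1$ and force $-\rho\dot u$ throughout $\Omega'$. Also $\|v\|_{L^1(\Omega')}\le C\|u\|_\infty$. Interior estimates therefore bound $\|v\|_{W^{2,4}(\Omega)}$ by the right side of (5.2).

Average the two traces on $\Gamma$, using the jump relations of the double layer. This gives
$$\frac{\mu^++\mu^-}2\,U(x)=v(x,h(x))+\frac{[\mu]}\pi\int_J\partial_y\big(\Phi(m(x,y))\big)U(y)\,dy.$$
Integrating by parts yields (5.1), with
$$V=\frac{2v}{\mu^++\mu^-}-\frac k2\Big[\Phi\Big(\frac{x_2-h(y)}{x_1-y}\Big)U(y)\Big]_{y=-3/2}^{y=3/2}.$$
The last term is smooth and symmetric in $\Omega$. It is divergence free because $(-m,1)\Phi'(m)=0$. ∎

By symmetry, $\nabla V(0,h(0))=\operatorname{diag}(-S_0,S_0)$ for a number $S_0$ with $|S_0|\le F$. Define
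$$\mathcal G(m,y)=-\frac{U_1'(y)+mU_2'(y)}{(1+m^2)^2},\qquad\mathcal K_n(\lambda,x,y)=\frac{(\lambda-m(x,y))^n}{x-y}\,\mathcal G(m(x,y),y).$$
We may differentiate (5.1), since $\partial_xm=O(|x-y|^{\gamma-1})$. With $E(x)=\nabla V(x,h(x))-\nabla V(0,h(0))$, we obtain
$$\begin{aligned}S&=S_0-(1,0)E(1,p)^T+\tfrac k2\int_J\mathcal K_1(p(x),x,y)\,dy,\\ W&=2pS_0+(-p,1)E(1,p)^T+\tfrac k2\int_J\mathcal K_2(p(x),x,y)\,dy.\end{aligned} \tag{5.3}$$

Let $m_0(y)=m(0,y)$. For $0<x\le1$ define the effective strain $\bar S$, a remainder $R$, and a majorant $H$:
$$\bar S(x)=S_0+k\int_x^{3/2}m_0(y)\,\mathcal G(m_0(y),y)\frac{dy}y,\qquad R=W-2p\bar S,$$
$$H(x)=F+\sup_{0<y\le3/2}|U'(y)|\min(x/y,y/x)^{1/8}.$$

**Lemma 6.** *Let $0<\beta\le1/4$. Let $\vartheta:(0,1]\to(0,1]$ satisfy $\vartheta(y)\le\vartheta(x)\max(x/y,y/x)^{1/8}$. Suppose that for $x/2\le x'\le x\le1$, with $d=x-x'$,*
$$|p(x)|\le M\vartheta(x),\qquad|p(x)-p(x')|\le M\vartheta(x)(d/x)^\beta.$$
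*Then, with $C=C(M,\beta)$ and with $\vartheta,H$ evaluated at $x$,*
$$|S-\bar S|\le C(\vartheta H+Fx^{1/2}),\qquad|R|\le C(\vartheta^2H+Fx^{1/2}), \tag{5.4}$$
$$|R(x)-R(x')|\le C(\vartheta H+Fx^{1/2})|p(x)-p(x')|+C(\vartheta^2H+Fx^{1/2})(d/x)^{2\beta}. \tag{5.5}$$
*If $\sup\vartheta$ is small in terms of $M$ and $\beta$, then also*
$$H\le C(F+|\bar S|),\qquad|\bar S(1)-S_0|\le C\vartheta(1)F. \tag{5.6}$$

*Proof.* Extend $\vartheta$ by $\vartheta(y)=\vartheta(\min(|y|,1))$. Since $p$ is odd about $0$ and about $1$, the hypotheses extend to $J$, up to constants. The terms containing $E$ satisfy (5.4) and (5.5) directly.

The function $m_0$ is odd and $\mathcal G(m_0(y),y)$ is even. Hence
$$\frac k2\int_{x<|y|<3/2}\mathcal K_n(\lambda,0,y)\,dy=n\lambda^{n-1}(\bar S(x)-S_0)\qquad(n=1,2).$$
It therefore remains to estimate
$$\int_J\big(\mathcal K_n(p(x),x,y)-\mathbf 1_{|y|>x}\,\mathcal K_n(p(x),0,y)\big)\,dy. \tag{5.7}$$
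We use $|\mathcal G|+|\partial_m\mathcal G|\le C|U'(y)|$, the formula $\partial_xm=(p(x)-m)/(x-y)$, and the fact that $m(x,y)$ is the average of $p$ between $x$ and $y$.

*The region $|y|\le2x$.* Here
$$|p(x)-m|\le C\vartheta\,(|x-y|/x)^\beta,\qquad|U'(y)|\le CH\,(x/|y|)^{1/8},$$
and the subtracted term is $O(\vartheta^nH/x)$. The contribution to (5.7) is $O(\vartheta^nH)$.

*The region $|y|>2x$.* For $0<\zeta\le x$ we have $|m(\zeta,y)|\le C\vartheta(y)$ and $|\partial_\zeta m(\zeta,y)|\le C(\vartheta(\zeta)+\vartheta(y))/|y|$. So for $|\lambda|\le C\vartheta(x)$,
$$|\partial_\zeta\mathcal K_n(\lambda,\zeta,y)|\le C\vartheta^nH\,(x/\zeta)^{1/8}(|y|/x)^{3/8}y^{-2}. \tag{5.8}$$
Integration in $y$ and in $\zeta\in(0,x)$ gives $O(\vartheta^nH)$. This proves (5.4).

For (5.5) we may assume $d\le x/8$, since otherwise (5.4) suffices. Put $\Delta p=|p(x)-p(x')|$, and split (5.7) at $|y|=2x$ for both points.

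In the far region use $\partial_\lambda\mathcal K_2=2\mathcal K_1$ and (5.8). The change is at most $C\vartheta H(\Delta p+\vartheta d/x)$. The same bound holds for the subtracted term in the near region.

On $|y-x|\le2d$, each of the two remaining integrals is $O(\vartheta^2H(d/x)^{2\beta})$. On the rest of the near region, for $\lambda$ between $p(x')$ and $p(x)$ and $\zeta\in[x',x]$,
$$|\partial_\lambda\mathcal K_2|\le C\vartheta\frac{|x-y|^{\beta-1}}{x^\beta}|U'(y)|,\qquad|\partial_\zeta\mathcal K_2|\le C\vartheta^2\frac{|x-y|^{2\beta-2}}{x^{2\beta}}|U'(y)|.$$
These contribute $C\vartheta H\Delta p+C\vartheta^2H(d/x)^{2\beta}$. This proves (5.5).

Finally let $\bar\vartheta=\sup\vartheta$. By (5.4), $|U'|\le C(|\bar S|+\bar\vartheta H+F)$. Also $|y\bar S'(y)|\le C\bar\vartheta H(y)$ and $H(y)\le H(x)\max(x/y,y/x)^{1/8}$. Inserting these bounds into the definition of $H$ gives
$$H(x)\le C(F+|\bar S(x)|)+C\bar\vartheta H(x).$$
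This proves the first part of (5.6). The second follows from $|\bar S(1)-S_0|\le C\vartheta(1)H(1)$. ∎

## 6. Proof of Theorem 2

### The data

Let $\rho_\flat,\mu_\flat$ be the coefficients for the flat layer $h=0$. There is a symmetric, divergence-free, Lipschitz field $\phi$ with
$$-\operatorname{div}(\mu_\flat\mathbb D\phi)+\nabla q=\Lambda\rho_\flat\phi,\qquad\Lambda>0,\qquad\phi_1(x,0)=-\pi^{-1}\sin\pi x.$$

To see this, consider the $H^1$ fields $(\psi'(x_2)\sin\pi x_1,-\pi\psi(x_2)\cos\pi x_1)$ with $\psi$ odd about $x_2=\frac12$. Use the dissipation form as inner product. The form $(\cdot,\cdot)_{\rho_\flat}$ defines a compact self-adjoint operator on this space. Its kernel consists of fields vanishing in a phase of positive density. The nonzero continuous functional $\psi'(0)$ vanishes on that kernel, so it is nonzero on some eigenfunction with positive eigenvalue. Both forms decouple over Fourier modes in $x_1$ and parity classes, so this eigenfunction solves the equation above. It is Lipschitz by Lemma 3(b).

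Set
$$\epsilon=\gamma^{3/4},\qquad\varsigma=\gamma^{3/8},\qquad z_1=k\epsilon/\gamma,\qquad N=6e^{\Lambda+3},\qquad\eta=Ne^{-z_1}.$$
As $\gamma\to0$, we have $z_1\to\infty$ and $\varsigma z_1\to0$, and $\eta$ tends to $0$ faster than any power of $\gamma$.

Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. Let $h_0$ be the even mean-zero periodic function with
$$h_0'(a)=\epsilon a^\gamma\chi(a)\qquad(0\le a\le1).$$
Let $u_0$ be $\eta$ times a radial mollification of $\phi$ at scale $\gamma$. These data have the limits stated in the theorem. By conservation of area, $h$ keeps mean zero as long as the interface is a graph.

Unless stated otherwise, constants now depend only on $\rho^\pm,\mu^\pm$ and $\chi$. In Step 4 we fix a time $t_1\in(0,\frac12)$ depending only on these. The exponent $\gamma$ is chosen last.

### The bootstrap

Let $\xi(a,t)$ be the horizontal position of the particle starting at $(a,h_0(a))$. By symmetry, $\xi(0,t)=0$ and $\xi(1,t)=1$. Functions of $x$ are evaluated at $x=\xi(a,t)$. For $0<a\le1$ put
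$$\theta=p(\xi,t),\qquad j=\frac{a\xi_a}\xi,\qquad\ell=2\int_0^t\bar S\,dt',\qquad\Theta=\epsilon a^\gamma e^\ell,\qquad z=z_1a^\gamma.$$
Since $\theta_t=W$,
$$\Theta_t=2\bar S\Theta,\qquad\partial_t(\theta/\Theta)=R/\Theta,\qquad\partial_t\log\xi_a=-S. \tag{6.1}$$
Define
$$\langle g\rangle_\beta=\sup|g|+\sup_{a/2\le a'<a\le1}\frac{|g(a)-g(a')|}{(1-a'/a)^\beta}.$$

We claim that for $t<T^*$ and $t\le1$, the interface is a graph and
$$\Theta\le3\epsilon,\qquad\Big|\frac{a\Theta_a}\Theta\Big|\le\varsigma,\qquad|\log j|\le\varsigma,\qquad\Big\langle\frac\theta\Theta-\chi\Big\rangle_{1/4}\le\varsigma, \tag{6.2}$$
$$2\int_0^{\min(t,t_1)}|\bar S|\,dt'\le e^{-z}. \tag{6.3}$$
These inequalities are strict at $t=0$. Step 1 shows that the quantities involved are continuous in time. In Steps 2–4 we assume the inequalities on $[0,T]$ and improve them.

**Step 1: continuity.** Consider a compact subinterval $[0,T']$ of $[0,T^*)$ on which the interface is a graph of small slope. In this step only, constants may depend on the solution.

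The map $\xi$ is uniformly bi-Lipschitz, and $|p(x)|\le Cx^\gamma$. Also $F\in L^1_t$, by (5.2), (2.4) and (4.1). Hence $H$, $\bar S$ and $x\bar S'$ lie in $L^1_tL^\infty_x$.

Since $p$ is bounded in $C^\gamma$, the quantity $\langle\theta/a^\gamma\rangle_\beta$ is bounded for $\beta=\gamma$. Suppose it is bounded for some $\beta\le1/4$. Lemma 6 with $\vartheta=x^\gamma$ gives, for $a/2\le a'\le a$,
$$|\partial_t(\theta(a)-\theta(a'))|\le b(t)\big(|\theta(a)-\theta(a')|+a^\gamma(1-a'/a)^{2\beta}\big),\qquad b\in L^1.$$
By Gronwall's lemma it is bounded for $2\beta$. After finitely many doublings we reach $\beta=1/4$. The same inequality and (5.4) then give $\langle\theta_t/a^\gamma\rangle_{1/4}\in L^1_t$. So all quantities in (6.2) and (6.3) are continuous in time, uniformly in $a$.

**Step 2: the outer strain.** By (6.2) the slope is $O(\epsilon)$, so Lemma 3(a) applies with constants independent of $\gamma$. Use Proposition 4, inequality (2.4) with $p=4$ and $\alpha=3/4$, and (5.2). They give
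$$\|u\|_{H^1}\le C\eta,\qquad\|u\|_{W^{1,8}}\le C\eta t^{-1/2},\qquad F\le C\eta t^{-7/8}. \tag{6.4}$$

We show that, as $\gamma\to0$ with $t_1$ fixed,
$$S_0(t)/\eta=e^{-\Lambda t}+o(1)\quad\text{uniformly on }[t_1,T]. \tag{6.5}$$
The field $w=u/\eta-e^{-\Lambda t}\phi$ satisfies, for some pressure $q$,
$$\rho\dot w-\operatorname{div}(\mu\mathbb Dw)+\nabla q=e^{-\Lambda t}\big[\Lambda(\rho-\rho_\flat)\phi-\rho u\cdot\nabla\phi+\operatorname{div}((\mu-\mu_\flat)\mathbb D\phi)\big].$$
The coefficients differ from the flat ones on a set of measure $O(\epsilon)$. So the right side is $O(\epsilon^{1/2})$ in $H^{-1}$, and the energy estimate gives $\sup_t|w|_\rho=o(1)$.

On $[t_1,T]$, (6.4) bounds $w$ in $C^{3/4}$. The interface borders a phase of positive density, so $w=o(1)$ uniformly on it.

In (5.1), write $U'(y)=\partial_y(U(y)-U(x))$ and integrate by parts. The integral is then $O(\epsilon\|U\|_{C^{3/4}})=o(\eta)$. Since $V_1(x,h(x))=-S_0x+O(Fx^{3/2})$ for $0<x\le1$, we obtain
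$$\frac{S_0}\eta\,x=e^{-\Lambda t}\,\frac{\sin\pi x}\pi+O(t_1^{-7/8}x^{3/2})+o(1).$$
Letting $\gamma\to0$ and then $x\to0$ proves (6.5).

**Step 3: amplification across scales.** Define $\vartheta$ by $\vartheta(\xi(a,t))=\Theta(a,t)$. By (6.2),
$$a^2\le\xi\le a^{1/2},\qquad|x\vartheta'/\vartheta|\le2\varsigma,\qquad m_0=\vartheta\,(1+O(\varsigma+x)).$$
Lemma 6 applies with $\beta=1/4$ and a fixed $M$. By (5.4), $\mathcal G(m_0(x),x)=\bar S+O(\vartheta H+Fx^{1/2})$. With (5.6) this gives
$$-x\bar S'=k\vartheta\bar S+e_1\bar S+e_2F,\qquad|e_1|+|e_2|\le C\vartheta\,(\varsigma+x^{1/2}). \tag{6.6}$$

Let $\Sigma=\exp\int_x^1(k\vartheta+e_1)\,dy/y$ and $\mathcal I=\int_x^1\vartheta\,dy/y$. Then $\log\Sigma=(k+O(\varsigma))\mathcal I+O(\epsilon)$. In particular $\Sigma^{-1}\le Ce^{-k\mathcal I/2}$, so $\int_0^1|e_2|\Sigma^{-1}dy/y\le C\varsigma$.

Integrate (6.6) from $x=1$, using (5.6) and $k\vartheta\,dx/x=je^\ell dz$. We find
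$$\bar S=(S_0+O(\varsigma F))\,\Sigma,\qquad\log\Sigma=(1+O(\varsigma))\int_z^{z_1}e^\ell\,dz'+O(\epsilon). \tag{6.7}$$
By (6.4) and (6.5),
$$\bar S\ge\tfrac12e^{-\Lambda}\eta\,\Sigma>0\qquad\text{on }[t_1,T]. \tag{6.8}$$
Thus $|\ell|\le e^{-z}$ up to time $t_1$, and $\ell$ increases afterwards. With (6.1), for $t'\le t\le T$,
$$\ell\ge-e^{-z},\qquad\Theta(a,t')\le e\,\Theta(a,t),\qquad\int_0^t\Theta\,(|\bar S|+F)\,dt'\le C\Theta(a,t)\le C\epsilon. \tag{6.9}$$
The last bound controls the errors, however large the strain becomes.

**Step 4: improving the bounds.** For $0<y\le x$, (5.4) and the definition of $\bar S$ give
$$|S(y)-\bar S(x)|\le C\vartheta(x)H(x)(x/y)^{1/4}+CF.$$
Since $\partial_t\log j=-S(\xi)+\xi^{-1}\int_0^\xi S$, it follows from (5.6), (6.4) and (6.9) that $|\log j|\le C\epsilon$.

By (5.4) and (5.5), the supremum of $|R/\Theta|$ on $[a/2,a]$ and its scaled $\frac14$-Hölder seminorm there are at most
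$$C(\Theta H+Fa^{1/4}/\Theta)\le C(\Theta|\bar S|+F/\epsilon).$$
Integrating (6.1) in time for each $a$ gives $\langle\theta/\Theta-\chi\rangle_{1/4}\le C(\epsilon+\eta/\epsilon)\le C\epsilon$.

Next multiply (6.6) by $2j$ and integrate in time. By (6.1) and (6.9),
$$-a\ell_a=k(\Theta-\epsilon a^\gamma)+O\big((\varsigma+a^{1/4})\Theta\big).$$
In particular $|a\Theta_a/\Theta|\le C\epsilon$. Since $a\partial_a=k\epsilon a^\gamma\partial_z$, the same identity reads
$$\partial_ze^{-\ell}=1-e^{-\ell}+O(\varsigma+a^{1/4}).$$
For $t<T^*$, the function $\ell$ has a finite limit $\ell(0,t)$ at $a=0$, because $m_0(y)=O(y^\gamma)$. Also
$$\int_0^za^{1/4}dz'\le4\gamma z\le C\epsilon(1-e^{-z}).$$
Integrating from $z=0$ therefore gives
$$e^{-\ell(a,t)}=(1+O(\varsigma))(1-e^{-z})+e^{-z}e^{-\ell(0,t)}. \tag{6.10}$$
The last term is positive, and $z/(1-e^{-z})\le1+z$. Hence
$$\Theta=\frac\gamma k\,ze^\ell\le(1+C\varsigma)\frac\gamma k(1+z)\le2\epsilon.$$

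Finally let $t\le t_1$. Then $e^\ell\le1+2e^{-z}$. Since $\varsigma z_1\to0$, (6.7) gives $\Sigma\le e^{z_1-z+3}$. So $|\bar S|\le CNt^{-7/8}e^{-z}$, with $C$ independent of $t_1$. We fix $t_1$ so that $16CNt_1^{1/8}\le\frac12$. This improves (6.3) by a factor of $2$.

For small $\gamma$ we have $C\epsilon<\varsigma$, so every bound has been strictly improved. The slope stays $O(\epsilon)$, so the interface remains a graph. This proves the claim.

**Step 5: finite lifespan.** Suppose $T^*>1$. By (6.9), $e^\ell\ge1-e^{-z}$, so (6.7) gives $\Sigma\ge e^{z_1-z-2}$. Consider the label with $z=1$. By (6.8), $\bar S\ge\frac12Ne^{-\Lambda-3}=3$ on $[t_1,1]$. At time $1$ we therefore have $\ell\ge-1+6(1-t_1)\ge2$.

But at that label (6.10) gives $e^{-\ell}\ge(1-C\varsigma)(1-e^{-1})>\frac12$. This contradiction proves $T^*\le1$.

**Step 6: the corner.** Suppose $\ell(0,t)$ were bounded on $[0,T^*)$. By (6.9) and (6.10), $\ell$ would be bounded. By (6.1), (5.4) and (6.9), $\log\xi_a=-\ell/2+O(\epsilon)$, so $\xi$ would be uniformly bi-Lipschitz. Then (6.2) would bound $p$ in $C^\gamma$. Since $u$ is bounded in $H^1$, the solution would continue past $T^*$, which is impossible. Hence $T^*>t_1$ and $\ell(0,t)\uparrow\infty$ as $t\uparrow T^*$.

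By (6.4), $h_t=U_2-pU_1\in L^1_tL^\infty_x$. So $h(t)$ converges uniformly to an even Lipschitz function $h_*$.

Choose $x_0\in(0,\frac14)$ with $z_1x_0^{\gamma/2}\le\frac12$, and let $x$ lie in a compact subset of $(0,x_0)$. Its label lies in $[x^2,x^{1/2}]$. So $\chi=1$ there, and $z$ stays in a compact subset of $(0,\frac12]$. By (6.2) and (6.10), as $t\uparrow T^*$,
$$p(x,t)=(1+O(\varsigma))\,\frac\gamma k\,\frac z{1-e^{-z}+o(1)}.$$
For $t$ close to $T^*$ this lies in $[\gamma/2k,\,2\gamma/k]$, uniformly on the compact set. The same bounds therefore hold for $h_*'$ a.e. on $(0,x_0)$. This proves Theorem 2. ∎
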